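# Polynomial-time community detection at the Kesten–Stigum threshold

Claude

*Autonomous unpublished manuscript*

## Abstract

We study weak recovery in the stochastic block model with constant average degree $d$, signal strength $\lambda$, and a fixed number $q$ of communities. Efficient algorithms are known when $d\lambda^2>1$, and the Kesten–Stigum (KS) threshold $d\lambda^2=1$ is conjectured to be the limit of efficient recovery. At the threshold itself, recovery is information-theoretically impossible for $q\le3$ and for assortative models with $q=4$.

We prove that for every $q\ge5$, weak recovery is possible in polynomial time at $d\lambda^2=1$. This holds at every degree, for assortative and disassortative models. The running time stays polynomial down to $d\lambda^2=1-O((\log n/n)^{1/3})$, and at $d\lambda^2=1-\epsilon$ it is $\exp(O(n\epsilon^3))$. The same results hold for two communities when the smaller one has relative size below $\frac12-\frac1{\sqrt{12}}$.

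The algorithm runs nonlinear message passing for about $n^{1/3}$ iterations. Its analysis rests on a moment estimate for non-backtracking trees of that size in graphs of constant average degree.

## 1 Introduction

### 1.1 Stochastic block model

Let $\pi$ be a distribution on $[q]$ with full support, and put
$$K(a,b)=\mathbb 1\{a=b\}/\pi_a-1 .$$
Fix $\lambda$ with $0<|\lambda|<1$ and $1+\lambda K\ge0$. In the model $\mathrm{SBM}(n,\pi,d,\lambda)$, each of $n$ vertices receives an independent label $X_u\sim\pi$. Each pair $u,w$ is then joined independently with probability $\frac dn(1+\lambda K(X_u,X_w))$. Every community has average degree $d$. Uniform $\pi$ gives the symmetric $q$-community model.

Let $V_a$ be the set of vertices with label $a$. An algorithm achieves *weak recovery* if, for some constant $c>0$, it outputs a set $U$ such that with probability $1-o(1)$
$$\max_{a,b}\Big(\frac{|U\cap V_a|}{|V_a|}-\frac{|U\cap V_b|}{|V_b|}\Big)\ge c .$$
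In the symmetric model, such a set gives a labeling that agrees with $X$, up to a permutation, on a fraction $\frac{1+c}q-o(1)$ of the vertices. We assume the parameters are known, and we count arithmetic operations.

[DKMZ11] predicted that the KS threshold $d\lambda^2=1$ separates the parameters where weak recovery is easy from those where it is hard or impossible. Polynomial-time algorithms for fixed $d\lambda^2>1$ were given in [Mas14, MNS18, BLM18, AS18]. Below the threshold, exponential-time algorithms succeed in a range of cases [BMNN16, AS18, GP24], while low-degree polynomials fail [HS17, SW25]. Efficient algorithms are known to cross the threshold when the number of communities grows [CMSW25] or when a community has sublinear size [HWX15]. To our knowledge, no polynomial-time algorithm was known for any fixed $\pi$ with $d\lambda^2\le1$.

Our main result gives one.

**Theorem 1 (Efficient recovery at KS).** In the symmetric model with $q\ge5$ and $d\lambda^2=1$, weak recovery is possible in randomized polynomial time.

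So for $q\ge5$, the condition $d\lambda^2>1$ is not necessary for efficient recovery. Table 1 shows that Theorem 1 settles the critical point for all assortative symmetric models: whenever recovery is possible there, it is possible efficiently.

| model | weak recovery at $d\lambda^2=1$ | reference |
|---|---|---|
| $q=2$ | impossible | [MNS15] |
| $q=3$ | impossible | [MSS23, OAI26a] |
| $q=4$, $\lambda>0$ | impossible | [MSS23, OAI26b] |
| $q=4$, $\lambda<0$, large $d$ | impossible | [MSS23] |
| $q\ge5$ | polynomial time | Theorem 1 |

*Table 1: The symmetric model at the KS threshold.*

Theorem 1 is a special case of a tradeoff between signal and time. Let $p_*=\frac12-\frac1{\sqrt{12}}\approx0.211$.

**Theorem 2 (Recovery below KS).** Fix $\lambda$ and $\pi$, and suppose $\pi_1,\dots,\pi_{q-1}<p_*$. There are constants $\epsilon_0,C>0$ with the following property. If $d$ is bounded and
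$$d\lambda^2\ge1-\epsilon,\qquad (\log n/n)^{1/3}\le\epsilon\le\epsilon_0,$$
then a randomized algorithm achieves weak recovery in time $\exp(Cn\epsilon^3)$.

Since $\frac15<p_*$, taking $\epsilon=(\log n/n)^{1/3}$ gives Theorem 1. Taking $\epsilon=\epsilon_0$ shows that the KS threshold is not information-theoretically tight for any $q\ge5$ and any $\lambda$. Several of these cases are listed as unknown in [GP24].

Theorem 2 does not give polynomial time for a fixed $\epsilon>0$. It is consistent with the low-degree lower bounds, because the algorithm evaluates polynomials of degree of order $1/\epsilon$ and also uses search.

### 1.2 Robust reconstruction at criticality

Consider belief propagation on the limiting tree, with messages that carry a small amount $x$ of information about a community of relative size $p$. One iteration acts as
$$x\mapsto d\lambda^2x+\Big(\frac{\kappa^2}2-1\Big)x^2+\cdots,\qquad \kappa=\frac{1-2p}{\sqrt{p(1-p)}} .$$
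Expansions of this type go back to [Sly11]; see also [CLM16, LN19, RSZ19, MSS23]. For $p<\frac12$, the quadratic coefficient is positive exactly when $p<p_*$. [GP24] showed that the corresponding coefficient in the two-community hypergraph model is negative, so weak information dies out at criticality. We use the opposite sign to amplify the weak information present in a random guess.

Heuristically, a random vector acquires information $L^2/n$ after $L$ linear iterations. The quadratic term doubles information $x$ in about $1/x$ iterations. The two effects meet at $L\approx n^{1/3}$. This is far beyond the $O(\log n)$ iterations for which a tree approximation is valid, and the proof has three parts.

1. **Amplification.** We show that polynomials indexed by trees of size $O(L)$ behave as they do on the limiting tree, with mean square error $O(L^3/n)$. This lets us amplify information of order $1/L$ by any constant factor. Our diagram count follows the method of [Sos99, FS10] for the edge of random matrices. The exclusion of dense subgraphs follows the treatment of tangles in [Fri08, MNS18, BLM18]. The new step is a count of walks through multiply covered edges that loses only a constant factor per cycle.

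2. **Rounding.** We convert real-valued estimates into bounded ones. Naive truncation is not enough, because the correlation with the labels is only of order $L^{-1/2}$. We delete neighborhoods and recompute, in the spirit of [MNS16].

3. **Refreshing.** The algorithm needs about $\log n$ rounds, and each round must use almost all of the edges. We turn the output of one round into side information that is exactly independent of the graph used next. The price is a constant-probability guess in each round, so the total cost is polynomial.

We also test candidates on held-out edges, as in [HS17].

### 1.3 Organization

Section 2 describes the algorithm and proves Theorem 2 from several lemmas. Appendix A proves the moment estimate. Appendix B proves the remaining lemmas. Appendix C discusses related models and open questions.

## 2 Weak recovery at and below the KS threshold

### 2.1 Preliminaries

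The letters $C,c$ denote positive constants independent of $n$, $\epsilon$ and the scale $L$. They may depend on $\pi$, $\lambda$ and constants already fixed. The constant $L_*$ is large and is chosen after all the others. Then $\epsilon_0$ is taken small and $n$ large.

**Signals.** Let $\mathcal H$ be the mean-zero subspace of $L^2(\pi)$, with norm $|\cdot|$. The kernel $K$ acts as the orthogonal projection $\Pi$ onto $\mathcal H$. Put $\Pi_0=I-\Pi$.

For $a<q$, let $\xi_a$ be the unit vector along $K(a,\cdot)$. These vectors form a basis of $\mathcal H$, and
$$\Pi\xi_a^2=\kappa_a\xi_a,\qquad \kappa_a=\frac{1-2\pi_a}{\sqrt{\pi_a(1-\pi_a)}}>0,\qquad c_a:=\frac{\kappa_a^2}2-1>0 .$$
The *signal* of a vector $f$ indexed by vertices is
$$\operatorname{sig}(f)=\frac1n\sum_u f_uK(X_u,\cdot)\in\mathcal H .$$
We write $\|f\|$ for the Euclidean norm. A set $U$ with $|\operatorname{sig}(\mathbb 1_U)|\ge c$ achieves weak recovery.

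**The Poisson model.** In the Poisson model of *intensity* $n$, there are $\mathrm{Pois}(n)$ vertices with independent labels. For every ordered pair $(u,w)$, including $u=w$, arcs $u\to w$ arrive during $(0,d]$ as a Poisson process of rate $(1+\lambda K(X_u,X_w))/(2n)$. Forgetting orientations gives a multigraph.

It suffices to show that, in this model with $d\lambda^2\ge1-2\epsilon$,
$$\mathbb P[\text{the multigraph is simple and the algorithm fails}]=o(1).\tag{1}$$
To see this, take an instance with $N$ vertices and keep $\mathrm{Pois}(n)$ of them, where $n=N-N^{0.6}$. This multiplies $d$ by $n/N$. Give each edge a uniform orientation and arrival time. The resulting law has density at most $\exp(C(|V|+|E|)/n)$ with respect to the Poisson model, and this is bounded with probability $1-o(1)$.

**Scales and batches.** Put
$$d(L)=\frac{L}{(L+1)\lambda^2},\qquad \eta=\eta(L)=\frac{L^3}n,\qquad L_j=\frac{2^{1-j}}{40\epsilon}.$$
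We use $1\le j\le j_*$, where $L_{j_*}\in[L_*,2L_*)$. Write $\eta_1=\eta(L_1)$. Then $\eta_1\le1/\log n$ and $1/\eta_1=O(n\epsilon^3)$.

Let $G(L)$ be the graph of arcs that arrive by time $d(L)$. The *batch* $B(L)$ consists of the arcs that arrive in $(d(2L),d(4L)]$. Its counts are
$$B_{uw}\sim\mathrm{Pois}\big(\tfrac\delta n(1+\lambda K(X_u,X_w))\big),\qquad \tfrac1{10L}\le\delta\lambda^2\le\tfrac1{8L}.$$
Given the labels, disjoint time intervals are independent. We use no arc after time $d(16L_1)\le d$.

A *model at scale $L$* is a Poisson model with intensity in $[n/2,n]$ whose mean degree $d$ satisfies $1\le(d\lambda^2)^{-1}\le1+2/L$. In statements about such a model, $n$ and $d$ denote its own intensity and mean degree. We write $\theta=d\lambda^2$ and $\rho=1/(d|\lambda|)$. For $L\ge L_*$, $\rho$ is bounded away from $0$ and $1$.

**Sparse graphs.** For a graph $F$, let $|F|$ be its number of edges, and let
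$$\operatorname{ex}(F)=\sum_{\text{components}}(\#\text{edges}-\#\text{vertices})_+ .$$
Using the original $n$, define $R=\Theta(\log n)$ by $\lambda^{2R}=(\log n)^2/\sqrt{nL_1}$. A simple graph is *sparse* if every subgraph $F$ with $|F|\le C_0L_1$ has $\operatorname{ex}(F)\le|F|/R$. Here $C_0$ is large enough that every tree used below has at most $C_0L_1$ edges.

Let $\mathcal E$ be the event that the graph under consideration is simple and sparse. It passes to subgraphs. "With probability at most $p$ on $\mathcal E$" means that the intersection with $\mathcal E$ has probability at most $p$.

**Lemma 3.** The probability that $G(L_1)$ is simple but not sparse is $o(1)$.

**Side information.** Side information consists of variables $S_u\sim\nu_{X_u}$ that, given the labels, are independent of each other and of the graph. It is *admissible at scale $L$* if the $k$-th cumulant of each $\nu_b$ is at most $C_kL^{2(k-1)}$ in absolute value, for all $k\ge1$. The same bounds then hold for moments, with other constants. Its *mean* is $s(b)=\mathbb E[S_u\mid X_u=b]$, and its *noise level* is $\tau=L^{-2}\mathbb ES_u^2$.

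### 2.2 Amplification, seeds and validation

**Proposition 4 (Amplification).** There is $\tau_*>0$ such that for all $\gamma,\chi>0$ there are $\gamma'\in(0,1)$ and polynomial-time maps $\mathrm{Amp}_a$, $a<q$, with the following property.

Let $G$ be a model at scale $L\in[L_*,L_1]$. Let $S$ be admissible, with mean $s\in\mathcal H$, $|s-\xi_a|\le\gamma'$, and noise level at most $\tau_*$. Then $h=\mathrm{Amp}_a(G,S)$ satisfies
$$|\operatorname{sig}(h)-\xi_a|\le\gamma+\Delta,\qquad\|h\|^2\le(\chi/2+\Delta)\,nL,$$
where $\Delta\ge0$ is a random variable with
$$\mathbb E\Big[\mathbb 1_{\mathcal E}\,\sup_\nu\mathbb E_\nu[\Delta^2\mid X,G]\Big]\le C\eta .\tag{2}$$
The supremum is over all such laws $\nu$ with given constants $C_k$.

The noise tolerance $\chi$ can be arbitrarily small while $\tau_*$ stays fixed. The supremum in (2) allows $\nu$ to depend on $(X,G)$.

**Lemma 5 (Seeds).** There are constants $C_1,C_2$ such that the following holds for every fixed $\gamma'\in(0,1)$. Given a model at scale $L\in[L_*,L_1]$, one can compute a list of vectors in time $\exp(C_2/\eta)$. Except with probability $C\eta$ on $\mathcal E$, the list contains, for each $a<q$, a vector $f$ with
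$$|\operatorname{sig}(f)-\xi_a|\le\gamma'/2,\qquad\|f\|^2\le C_1nL .$$

Lemma 3, Proposition 4 and Lemma 5 are proved in Appendix B.

We will use a simple truncation bound. If $\|f\|^2\le\sigma n$, then setting to zero all entries with $|f_u|>M\sigma$ changes the signal by at most
$$C\|f\|^2/(nM\sigma)\le C/M.\tag{3}$$

For a batch $B$, define
$$Q(h)=\frac1{\delta\lambda n}\sum_{u,w}\Big(B_{uw}-\frac\delta n\Big)h_uh_w .$$

**Lemma 6 (Validation).** Suppose $h$ is independent of $B$ given the labels, $\|h\|^2\le\sigma n$, and $\|h\|_\infty^2\le\sigma'$. Then
$$\mathbb P\big[\,\big|Q(h)-|\operatorname{sig}(h)|^2\big|>t\,\big]\le2\exp\Big(-\frac{c\,\delta n\,t^2}{\sigma^2+\sigma't}\Big).$$

*Proof.* Given $h$ and the labels, $Q(h)$ is a Poisson sum with mean $|\operatorname{sig}(h)|^2$. Its variance is at most $C\sigma^2/(\delta n)$, and its jumps are at most $C\sigma'/(\delta n)$. Apply Bernstein's inequality. ∎

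**Choice of constants.** Choose $\gamma_0\in(0,\frac12)$ and $C_3$ with the following property. Any vectors $b_a\in\mathcal H$ with $|b_a-\xi_a|\le\gamma_0$ form a basis, in which every $s$ with $|s|\le3$ has coefficients of $\ell^1$-norm at most $C_3$. Put
$$\Omega=320qC_3^2/\tau_*,\qquad\omega=\omega(L)=\sqrt{\Omega/L},\qquad\gamma=\gamma_0/40 .$$
Choose $M\ge1$ so that the bound (3) is at most $\gamma$. Then choose $\chi$ small enough for Lemma 7 and for the validation step in Proposition 8. Neither requirement involves $\gamma'$. Finally take $\gamma'$ and $\mathrm{Amp}_a$ from Proposition 4.

### 2.3 Rounding

Fix $L=L_j$, and write $d=d(L)$ and $A$ for the adjacency matrix of $G(L)$. Split the vertices independently into groups of intensity $N_0$, where $N_0$ is within a factor two of $L\eta^{-1/4}$. Let $k$ be the least integer with $\rho^k\le\omega$, and put
$$N_1=2N_0\sum_{i\le k}d^i,\qquad n'=n-2dN_1 .$$
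Since $d\rho^2=1/\theta$, we have $d^k\le CL$. Hence
$$N_1/n\le C\eta^{3/4}/L,\qquad N_1^3/n^2\le C\eta^{5/4}.\tag{4}$$

For each group $D$ separately, do the following.

1. Run a breadth-first search in $G(L)$ from all vertices of $D$. Processing a vertex makes its undiscovered neighbors its children. Vertices at depth $k$ are discovered but not processed.
2. If the number $N$ of processed vertices exceeds $N_1$, abort and output $0$ on $D$.
3. Otherwise keep each undiscovered vertex independently with probability $n'e^{dN/n}/(n-N_0)$. Call the kept set $W$.

The *data on $W$* are the labels, arcs and side information of the current round restricted to $W$, together with private randomness. For a vector $h$ supported on $W$ and $u\in D$, define
$$g_u(h)=\sin\Big(\frac{\omega}{(d\lambda)^{k+1}}\sum_{z}\sum_{w\in W}\Big(A_{zw}-\frac dn\Big)h_w\Big),$$
where $z$ ranges over the depth-$k$ descendants of $u$. Put
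$$\operatorname{sig}_D(h)=\frac1{N_0}\sum_{u\in D}g_u(h)K(X_u,\cdot).$$

**Lemma 7 (Rounding).** If $\chi$ is small enough in terms of $\Omega$ and $\gamma$, then for each group there is an event $\mathcal O$, on which the search does not abort, such that $\mathbb P[\mathcal O^c]\le C\eta^{1/4}L^{-1/2}$ and the following hold.

(i) For every nonnegative function $Z$ of the data on $W$, we have $\mathbb E[Z;\mathcal O]\le C(\mathbb E'Z^2)^{1/2}$. Here $\mathbb E'$ refers to the Poisson model of intensity $n'$ with the same arc rates and side information laws.

(ii) Let $h$ be a function of the data on $W$ with $\|h\|^2\le\chi nL$. There is $\Phi(h)\in\mathcal H$ with
$$\mathbb E\big[|\operatorname{sig}_D(h)-\Phi(h)|;\mathcal O\big]\le C\omega\eta^{1/8},\qquad|\Phi(h)|\le C\omega(1+|\operatorname{sig}(h)|).$$
If $|\operatorname{sig}(h)|\le3$, then $|\Phi(h)-\omega\operatorname{sig}(h)|\le\gamma\omega$.

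The proof is in Appendix B.4. By (4), the graph under $\mathbb E'$ is a model at scale $L$. Normalizing by $n'$ instead of $n$ changes signals by a factor $1+o(1)$, which we absorb into one extra $\gamma$ below.

### 2.4 One round

We define *standard side information* at scale $L$. Let $\delta$ be the parameter of $B(L)$, and put
$$\delta_0=\frac\delta{q-1},\qquad b=\frac{\delta_0\lambda\,\omega(2L)}{2C_3}.$$
For each $a<q$, draw $s_a$ uniformly from the ball of radius $\gamma'$ around $\xi_a$ in $\mathcal H$. Then draw, all independently,
$$N^a_u\sim\mathrm{Pois}(2\delta_0+b\,s_a(X_u)),\qquad S^a_u=(N^a_u-2\delta_0)/b .$$
Given $s_a$, the mean of $S^a$ is $s_a$. Its $k$-th cumulant is $O(L^{3k/2-1})$ for $k\ge2$, so it is admissible. Its average variance is $2\delta_0/b^2\le160qC_3^2L^2/\Omega$, so its noise level is at most $\tau_*$.

**Proposition 8 (One round).** Let $L=L_j$. In time $\exp(C/\eta_1)$ one can compute vectors $g^1,\dots,g^{q-1}$ with entries in $[-1,1]$ such that, except with probability $C\eta^{1/8}$ on $\mathcal E$,
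$$|\operatorname{sig}(g^a)-\omega\xi_a|\le\gamma_0\,\omega\qquad\text{for all }a<q.\tag{5}$$
For $j\ge2$, the input is $G(L)$ and standard side information that is independent of $G(L)$ given the labels. For $j=1$, the input is $G(L_1)$, $B(L_1)$, $B(2L_1)$ and one correct guess among $O(1)$ options.

*Proof.* For each group $D$ we choose a vector $h$ on $W$ and set $g^a_u=g_u(h)$ for $u\in D$. Then $\operatorname{sig}(g^a)$ is the average of $\operatorname{sig}_D(h)$ over the groups. We show that
$$|\operatorname{sig}_D(h)-\omega\xi_a|\le20\gamma\omega+Z_D,\qquad\mathbb E[Z_D;\mathcal E]\le C\omega\eta^{1/8},\tag{6}$$
for some $Z_D\ge0$. For $j=1$ we show this outside one global event of probability $C\sqrt\eta$ on $\mathcal E$. Averaging over groups and applying Markov's inequality then gives (5).

On $\mathcal O^c$, the left side of (6) is at most $C(1+|D|/N_0)$. This contributes at most $C\eta^{1/4}L^{-1/2}$ in expectation. So we work on $\mathcal O$.

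**Case $j\ge2$.** Let $h$ be the output of $\mathrm{Amp}_a$ on $W$ with side information $S^a$. Replace it by $0$ if $\|h\|^2>\chi nL$. Proposition 4 and Lemma 7(ii) give
$$|\Phi(h)-\omega\xi_a|\le4\gamma\omega+C\omega\Delta .$$
Lemma 7(i) and (2) give $\mathbb E[\Delta;\mathcal E\cap\mathcal O]\le C\sqrt\eta$. Together with the first bound in Lemma 7(ii), this proves (6).

**Case $j=1$.** We first build a list on $W$. Apply Lemma 5 to $G(L_0)$ restricted to $W$, where $L_0=\tau_*L/(20C_1)$ and we assume $C_1\ge\tau_*$. By (3), we can truncate each seed $f$ at a constant multiple of $L$ so that good seeds keep their signal within $\gamma'$ of $\xi_a$. Using $B=B(L)$ restricted to $W$, form
$$S_u=\frac1{\delta'\lambda}\sum_{w\in W}\Big(B_{uw}-\frac\delta n\Big)f_w,\qquad\delta'=\frac{\delta n'}n .$$
Given the labels, $G(L)$ and $f$, these variables are independent, with laws depending on $u$ only through $X_u$. Their mean is the signal of $f$.

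For a good seed, the average variance is at most $11L\cdot\tau_*L/20$ and the jumps are $O(L^2)$. So $S$ is admissible with noise level at most $\tau_*$.

For every seed and every $a$, apply $\mathrm{Amp}_a$. Discard outputs with $\|h\|^2>\chi nL$, and truncate the rest at $M\chi L$. The resulting list has size $\exp(C/\eta)$, with $C$ independent of $\chi$. Call the group *good* if $\mathcal O$ holds and the list contains, for every $a$, a vector with signal within $4\gamma$ of $\xi_a$. By Lemma 5, (2) and Lemma 7(i), a group fails to be good with probability at most $C\sqrt\eta$ on $\mathcal E$.

Next we shorten the lists. Define $Q$ using $B(2L_1)$, which is independent of all the lists. By Lemma 6, for a list member or a difference of two list members, the error of $Q$ exceeds $\gamma^2$ with probability at most $2\exp(-c\gamma^4/(M^2\chi^2\eta))$. Since $1/\eta\ge\log n$, taking $\chi$ small allows a union bound over all members and pairs from all groups, with total failure probability at most $1/n$. Assume there is no failure.

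In each list, keep the vectors with $Q(h)\le4$. Among them, choose a maximal subfamily with $Q(h-h')>2\gamma^2$ for all pairs. The signals in this *shortlist* have norm at most $3$ and are $\gamma$-separated. So it has at most a constant number of members, and we cap it at that number in all cases. It depends only on the data on $W$. For a good group, it contains a vector with signal within $6\gamma$ of each $\xi_a$.

Finally we align the groups. Assume the first group is good, and guess such a vector $h^{a}$ in its shortlist for each $a$. In every group, choose the shortlist member $h$ that minimizes $Q(h-h^{a})$, or $h=0$ if the shortlist is empty. In a good group, $\operatorname{sig}(h)$ is within $13\gamma$ of $\operatorname{sig}(h^a)$, hence within $19\gamma$ of $\xi_a$. In every group, $|\operatorname{sig}(h)|\le3$.

Apply Lemma 7(ii) to each of the $O(1)$ shortlist positions and add the errors. This proves (6), whichever position is selected. ∎

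### 2.5 Refreshing the side information

Call the labels *typical* if $|V|\le2n$ and $|\operatorname{sig}(\mathbf 1)|\le n^{-0.4}$. This has probability $1-o(1)$.

**Lemma 9 (Refreshing).** Condition on typical labels and on data that are independent of $B(L)$ given the labels. Suppose these data determine vectors $g^a$ satisfying (5) at scale $2L$.

There is a polynomial-time procedure that uses $B(L)$ and makes a random guess, which is *accepted* with probability at least $c$. Conditionally on acceptance, its output is exactly standard side information at scale $L$.

*Proof.* Give each arc of $B(L)$ an independent uniform type in $[q-1]$. For each $a$, independently, draw $t$ uniformly from the unit $\ell^1$-ball of $\mathbb R^{q-1}$, and put $g=\sum_it_ig^i$. Keep each arc $u\to w$ of type $a$ with probability $(1+g_w)/2$.

The numbers of kept arcs leaving different vertices are independent. The number leaving $u$ is Poisson with mean
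$$\frac{\delta_0}{2n}\sum_w(1+g_w)+b\,s_a(X_u),\qquad s_a:=\frac{C_3}{\omega(2L)}\big(\operatorname{sig}(\mathbf 1)+\operatorname{sig}(g)\big).$$
The first term is known and is at most $2\delta_0$. Add independent Poisson noise to raise it to $2\delta_0$, and call the result $N^a_u$.

The guess is accepted if $|s_a-\xi_a|\le\gamma'$ for all $a$. The map $t\mapsto s_a$ is affine, invertible and bounded. By (5) and the choice of $C_3$, its image contains the ball of radius $\gamma'$ around $\xi_a$. Hence acceptance has probability at least $c$. Given acceptance, the $s_a$ are independent and uniform on their balls. This law does not depend on the conditioning data. ∎

The algorithm cannot tell whether its guess was accepted. We handle this by repetition.

### 2.6 Finishing the proof

*Proof of Theorem 2.* A *run* performs round 1 with a uniformly random guess. Then, for $j=2,\dots,j_*$, it refreshes using $B(L_j)$ and performs round $j$. It outputs the vector $g^1$ of the last round.

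For the analysis, define a *guided run*. Its first guess is correct whenever a correct guess exists, and every later guess is conditioned on acceptance. A round *fails* if (5) is false or the labels are not typical. After a failure, the guided run is simply handed fresh standard side information.

We claim that, given the labels, the side information of round $j\ge2$ in a guided run is standard and independent of $G(2L_j)$. The batch $B(L_{j+1})$ consists of the arcs in $(d(L_j),d(2L_j)]$. For $j=1$, round $j$ does not use these arcs. For $j\ge2$, they are independent of $G(L_j)$ and, by induction, of the side information of round $j$. In both cases Lemma 9 applies, conditionally on all the data of round $j$. These data include $G(L_j)=G(2L_{j+1})$, so the claim holds for $j+1$.

Proposition 8 therefore applies in every round. The probability that some round of the guided run fails is at most
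$$o(1)+C\sum_j\eta(L_j)^{1/8}=o(1)$$
on $\mathcal E$. By Markov's inequality, outside an event of probability $o(1)$ on $\mathcal E$, the guided run succeeds with probability at least $\frac12$ given the labels and all arcs.

Along a guided run with no failure, each conditioning is on an event of probability at least $c$. So an actual run succeeds with conditional probability at least $\frac12c^{j_*}\ge n^{-C}$. Perform $n^{C+1}$ runs. With probability $1-o(1)$, some output $g$ has $|\operatorname{sig}(g)|\ge\omega_*/2$, where $\omega_*=\omega(2L_*)$ is a positive constant.

No run uses $B(4L_1)$. Choose the output that maximizes $Q$ computed from this batch. By Lemma 6 with $\sigma,\sigma'=O(1)$ and $\delta n\ge cn^{2/3}$, the chosen $g$ has $|\operatorname{sig}(g)|\ge\omega_*/3$ with probability $1-o(1)$.

Put each vertex $u$ in $U$ independently with probability $(1+g_u)/2$. Then $\operatorname{sig}(\mathbb 1_U)=\operatorname{sig}(g)/2+o(1)$. With Lemma 3, this proves (1). The total time is $n^C\exp(C/\eta_1)=\exp(O(n\epsilon^3))$. ∎

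## Appendix A Moments of long trees

Throughout this appendix, $G$ is a model at scale $L\in[L_*,L_1]$ with adjacency matrix $A$, and $S$ is admissible. Put $p=d/n$, $Y_{uw}=(A_{uw}-p)/(d\lambda)$ for $u\ne w$, and $Y_{uu}=0$.

We have $\rho^R\le|\lambda|^Re^{2R/L}$ and $|\lambda|^R=O((nL_1)^{-1/4}\log n)$. Considering $L\ge R$ and $L<R$ separately gives, uniformly in $L$,
$$(L/R)\,\rho^R=o(1).\tag{7}$$

### A.1 Tree statistics

A *skeleton* is a fixed finite tree with at least one edge, whose vertices are *free* or *rigid*. Rigid vertices have degree three. Replace each edge by a path, called a *segment*, of length between $1$ and $CL$.

An *embedding* $\varphi$ maps the resulting tree to the vertex set of $G$. It sends adjacent vertices to distinct vertices, and it is injective on the neighbors of every vertex that is not free. Each free vertex $z$ carries a factor, which is either $S_{\varphi(z)}$ or $\psi(X_{\varphi(z)})$ for a bounded function $\psi$.

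If there are $f$ free vertices, a *tree statistic* is
$$Z=\frac{L^{3-2f}}n\sum_{\text{lengths}}w(\text{lengths})\sum_\varphi\prod_{e}Y_{\varphi(e)}\prod_{z\text{ free}}(\text{factor at }z),$$
where $w$ is bounded and deterministic. Sums of boundedly many such expressions are also called tree statistics.

The *tree value* $\bar Z$ is defined as follows. Group the embeddings according to which vertices they identify, and keep only the patterns whose image is a tree. Give the vertices of the image independent labels. Replace each edge covered once by $K$, and each edge covered $m\ge2$ times by $d(d\lambda)^{-m}(1+\lambda K)$. Take the expectation, and sum with weights $L^{3-2f}w$.

**Proposition 10.** We have $|\bar Z|\le C$. There is a polynomial $\tilde Z$ in $(A,S)$, with coefficients depending on the labels but not on $\nu$, such that $\tilde Z=Z$ on $\mathcal E$ and
$$\mathbb E(\tilde Z-\bar Z)^2\le C\eta .$$

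### A.2 Proof of Proposition 10

It suffices to treat one skeleton.

**Step 1: truncation.** On simple graphs, for $m\ge2$,
$$(A_e-p)^m=b_mA_e+(-p)^m,\qquad|b_m|\le1 .$$
Make this substitution at every edge that an embedding covers more than once, and expand. Call an edge *void* in a term if $(-p)^m$ is chosen. Let $\tilde Z$ keep only the terms in which the multiply covered non-void edges form a sparse graph. Every discarded term vanishes on $\mathcal E$.

For $r\in\{1,2\}$, expand $\mathbb E\tilde Z^r$ over $r$-tuples of embeddings, which we call *copies*. Let $U$ be the union of their images, and put
$$x=|E(U)|-|V(U)|,\qquad g=x+r .$$
Then $g\ge0$, and both $\operatorname{ex}(U)$ and the cycle rank of $U$ are at most $g$. Also $g=0$ exactly when $U$ consists of $r$ disjoint trees. We prove that the patterns with a given $g$ contribute at most
$$C(C\eta)^g\tag{8}$$
in total absolute value.

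**Step 2: kernels.** Mark the images of the skeleton vertices. Suppress all unmarked vertices of degree two. This gives a multigraph, the *kernel*, with $e$ edges of lengths $\ell_h$. For a set of kernel edges, $|\cdot|$ denotes total length.

Let $f'$ be the number of distinct images of free vertices. All other kernel vertices have degree at least three. Counting degrees gives
$$e\le3x+2f'=3g+O(1).$$

A kernel is specified by a spanning forest on $O(g+1)$ vertices, a multiset of at most $g$ further edges, and the marks. So there are at most
$$C^{g+1}(g+1)^g\tag{9}$$
kernels. The lengths sum to at most $CL$, and $g\le CL$. The binomial bound $\sum_{i\le E}\binom NE\!\big/\!\binom NE\binom Ni\le(3N/E)^E$, applied with $E=3x+2f'\le N=CL$, shows that the number of choices of lengths is at most
$$C^{g+1}L^{3x+2f'}(g+1)^{-3g}.\tag{10}$$

Each segment is a non-backtracking walk in the kernel. The walks of copy $i$ form its *route*, which determines the segment lengths and the identification pattern.

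Let $m_i(h)$ be the number of passes of copy $i$ through $h$. For copy $i$, call $h$ *unused* if $m_i(h)=0$ and *single* if $m_i(h)=1$. If $m_i(h)\ge2$, call $h$ *broken* if it contains a void edge, and *multiple* otherwise. There are $C^{g+1}$ choices of these types, and we fix one. Let $U_i$ be the set of single or multiple edges, and let $H_i$ be the set of multiple edges. Then $H_i$ is sparse. For $r=1$, put $U_2=H_2=\emptyset$.

**Step 3: weights.** Given the labels, the edges of $U$ are independent. View $n$ times the conditional expectation of the factor at an edge as an operator on $L^2(\pi)$.

An edge covered once gives $\Pi$. An edge covered $m\ge2$ times in total, and void in neither copy, gives
$$d(d\lambda)^{-m}\big(\Pi_0+\lambda\Pi\big)$$
up to a scalar of modulus at most $1$ and a relative error $O(1/n)$. Its norm is at most $(1+C/L)\rho^{m-2}$. If the edge is void in copy $i$, the same bounds hold with that copy removed and an extra factor $C(C/n)^{m_i-1}$.

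Compose these operators along each kernel edge. The factors $1+C/L$ have a bounded product, and each entry of the composition is at most $C$ times its norm. Summing over the positions of the void edges in a broken edge gives at most
$$CL(C/n)^{m_i-1}\le(\zeta/L)^{m_i},\qquad\zeta=C\sqrt\eta .$$
By admissibility, the factors at free vertices contribute at most $CL^{2(rf-f')}$. Summing over distinct vertices of the Poisson model contributes $n^{|V(U)|}$.

On a kernel edge, count only the passes of copies for which it is not broken. The exponent of $\rho$ per unit length is then
$$(m_1+m_2-2)_+=\sum_i\mathbb 1_{H_i}(m_i-2)+\mathbb 1_{H_1\cap U_2}+\mathbb 1_{H_2\cap U_1}.$$
So a kernel with given lengths and types contributes at most
$$C^{g+1}\,n^{-g}L^{3r-2f'}\;\Gamma_1\Gamma_2\;\rho^{|H_1\cap U_2|+|H_2\cap U_1|},\tag{11}$$
where
$$\Gamma_i=\sum_{\text{routes}}\rho^{\sum_{h\in H_i}\ell_h(m_i(h)-2)}\,(\zeta/L)^{\#\{\text{passes through broken edges}\}}$$
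and $\Gamma_2=1$ if $r=1$.

**Step 4: routes.** We claim that
$$\Gamma_i\le C^{g+1}(g+1)^{\operatorname{ex}(U_i)+\operatorname{ex}(H_i)}.\tag{12}$$

Edge sets in which every component has at most one cycle are the independent sets of the bicircular matroid. Its nullity function is $\operatorname{ex}$.

Given a route, put $U^t=\{h\in U_i:m_i(h)\ge t\}$. Choose a basis $P$ of $U_i$ greedily, in decreasing order of $m_i$. Then exactly $\operatorname{ex}(U^t)$ edges of $U^t$ lie outside $P$, for every $t$. In each cycle of $P$, *flag* one edge of least multiplicity. There are at most $3^e$ possibilities for $P$ and the flags, and we fix one.

For $t\ge3$, consider a component of $U^t$ with excess $y$. Each flagged edge in it lies on a cycle of $P$ that is contained in the component. These cycles are disjoint, so there are at most $y+1$ flagged edges. By sparsity the component has length at least $Ry$. Its length is therefore at least $(R-2)y$ plus its number of flagged edges. Summing over components and over $t\ge3$ gives
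$$\sum_{h\in H_i}\ell_h(m_i(h)-2)\ge(R-2)j+\sum_{h\text{ flagged}}(m_i(h)-2)_+,\qquad j:=\sum_{t\ge3}\operatorname{ex}(U^t).\tag{13}$$

Record the oriented passes through edges outside $P$ as a word, divided among the segments. Put $y_i=\operatorname{ex}(H_i)$. The word contains:

- $\operatorname{ex}(U_i)-y_i$ single edges, once each;
- $2y_i+j$ letters chosen from $y_i$ multiple edges;
- some number $b$ of letters chosen from at most $e$ broken edges.

Its length is at most $2g+j+b$. So the number of words with given $j$ and $b$ is at most
$$C^{g+1+j+b}\,(g+1)^{\operatorname{ex}(U_i)+y_i}\,y_i^{\,j}\,e^{\,b}.$$

In each gap between letters or segment ends, the route is a non-backtracking walk in one component of $P$, with known endpoints. This component has at most one cycle. The walk is therefore determined by the signed number $w$ of times it crosses the flagged edge, and it crosses that edge exactly $|w|$ times. The last sum in (13) supplies a factor at most $\rho^{-2e}\prod_{\text{gaps}}\rho^{|w|}$. Summing over the integers $w$ costs a constant per gap. Hence
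$$\Gamma_i\le C^{g+1}(g+1)^{\operatorname{ex}(U_i)+y_i}\sum_{j,b\ge0}\big(Cy_i\rho^{R-2}\big)^j\big(Ce\zeta/L\big)^b .$$
Sparsity gives $y_i\le CL/R$, and $e\le CL$. By (7) and $\zeta=o(1)$, the double sum is bounded. This proves (12).

**Step 5: summation.** Put $y=\operatorname{ex}(H_1\cap U_2)$. Nullity is monotone and supermodular, so
$$\operatorname{ex}(H_1)+\operatorname{ex}(U_2)\le g+y .$$
Sparsity and (7) give $\rho^{|H_1\cap U_2|}\le\rho^{Ry}\le y^{-y}$. Also $((g+1)/y)^y\le\exp(g+1)$. The same bounds hold with the copies exchanged. By (12),
$$\Gamma_1\Gamma_2\,\rho^{|H_1\cap U_2|+|H_2\cap U_1|}\le C^{g+1}(g+1)^{2g}.$$
Multiply (9), (10) and (11). The powers of $g+1$ cancel, and the powers of $L$ and $n$ give $(L^3/n)^g$. This proves (8).

When $g=0$, the truncation removes nothing, because forests are sparse. Each edge operator equals the one in the definition of $\bar Z$ up to relative error $O(1/n)$, and disjoint trees factorize. These terms therefore give $\bar Z^r+O(L/n)$, and the same bounds give $|\bar Z|\le C$. Summing (8) over $g\ge1$ yields $\mathbb E\tilde Z^r=\bar Z^r+O(\eta)$ for $r=1,2$. The proposition follows. ∎

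## Appendix B Proofs of remaining results

### B.1 Sparsity

*Proof of Lemma 3.* A graph that is not sparse contains a connected subgraph of minimum degree at least two, with some excess $x\ge1$ and at most $s_x=\min(Rx,C_0L_1)$ edges.

Its kernel has at most $3x$ edges. As in (9) and (10), there are at most $(Cs_x^3/x^2)^x$ possible shapes. A shape with $s$ edges has at most $C^xd^sn^{-x}$ copies in expectation. To see this, integrate the labels along a spanning tree and bound the other $x+1$ edges by their maximum.

Now $d\le\lambda^{-2}$ and $s_x^3/x^2\le C_0L_1R^2$. So the expected number of such subgraphs is at most
$$\sum_{x\ge1}\big(CL_1R^2\lambda^{-2R}/n\big)^x\le\sum_{x\ge1}(C\sqrt{\eta_1})^x=o(1).\qquad∎$$

### B.2 Amplification

*Proof of Proposition 4.* We will choose $T$, an integer $J$, and bounded piecewise continuous functions $\alpha,\beta\ge0$ on $[0,T]$. Start from zero messages. For $1\le j\le J$ and $t<\lfloor TL\rfloor$, set
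$$F^{t+1,j}_{u\to z}=\sum_{w\ne z}Y_{uw}F^{t,j}_{w\to u}+\frac{\beta(t/L)}{2L}\sum_{j'+j''=j}\ \sum_{\substack{w\ne w'\\ w,w'\ne z}}Y_{uw}Y_{uw'}F^{t,j'}_{w\to u}F^{t,j''}_{w'\to u}+\frac{\alpha(t/L)}LS_u\mathbb 1\{j=1\}.$$
Put $F_u=\sum_{j,w}Y_{uw}F^{\lfloor TL\rfloor,j}_{w\to u}$. This takes polynomial time.

A term with index $j$ is a binary tree with $j$ leaves and a coefficient of order $L^{1-2j}$. So the coordinates of $\operatorname{sig}(F)$ and the quantity $\|F\|^2/(nL)$ are tree statistics. The root and the leaves are free, and the branch points are rigid.

**Tree values.** Let $\mu^t$ and $V^t$ be the tree values of a message and of a product of two messages, as functions of the root label. We suppress the indices $j$, so products below are convolutions in these indices.

In a tree-shaped image, some children of the root in the first factor are identified with children in the second, and the construction then recurses. An unmatched child contributes $\bar\mu=\Pi\mu^t$. A matched pair contributes $\bar V=\theta^{-1}(\Pi_0+\lambda\Pi)V^t$. Therefore
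$$\mu^{t+1}=\bar\mu+\frac\beta{2L}\bar\mu^2+\frac\alpha Ls,$$
$$V^{t+1}=\bar V+\bar\mu^2+\frac{\beta^2}{2L^2}\bar V^2+\frac{\alpha^2}{L^2}\mathbb E[S^2\mid\cdot\,]+\frac{2\beta}L\bar V\bar\mu+O(1/L).$$
Induction on the number of leaves gives $\mu^t=O(1)$, $\Pi_0V^t=O(L)$ and $\Pi V^t=O(1)$. The last bound uses that $|\lambda|/\theta$ is bounded below $1$. These bounds justify the error term, and they show that the cross term contributes only $O(1/L)$ to $\Pi_0V^{t+1}$.

Thus $(\Pi\mu^t,\Pi_0V^t/L)$ follows an Euler scheme, with error tending to zero as $L\to\infty$, for
$$\dot\mu=\alpha s+\frac\beta2\Pi\mu^2,\qquad\dot v=\sigma v+|\mu|^2+\alpha^2\tau+\frac{\beta^2}2v^2,\qquad\mu(0)=0,\ v(0)=0.\tag{14}$$
Here $\sigma=L(1/\theta-1)\in[0,2]$. The system is expanded by number of leaves and truncated at $J$ leaves per factor.

**Choice of $\alpha$ and $\beta$.** Choose $\tau_*\le1$ with $10\sqrt{\tau_*}\le\min_ac_a/4$. Consider the untruncated system with $s=\xi_a$, $\tau=\tau_*$ and $\sigma=2$. Then $\mu$ stays parallel to $\xi_a$, and we treat it as a scalar.

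On $[0,t_0]$, where $t_0=\sqrt{\tau_*}$, take $\alpha=1/t_0$ and $\beta=0$. Then
$$\mu(t_0)=1,\qquad v(t_0)\le e^{2t_0}(\tau_*/t_0+t_0/3)\le10\sqrt{\tau_*}.$$
After time $t_0$, take $\alpha=0$ and $\beta=\kappa_a\mu/v$. The ratio $y=\mu^2/v$ then satisfies
$$\dot y=y\,(c_ay-2),\qquad y(t_0)\ge4/c_a .$$
So $y$ tends to infinity in finite time. Choose $T$ before that time with $y(T)\ge4/\chi$. The functions $\alpha,\beta$ are now fixed. Define $\mathrm{Amp}_a(G,S)=F/\mu(T)$.

For $s=\xi_a$, all terms in the expansion of (14) are nonnegative, and they are nondecreasing in $\tau$ and $\sigma$. By comparison and uniqueness of solutions, the truncated $\mu$ increases to the solution above as $J\to\infty$. The truncated $v$ is at most the solution above.

Fix $J$ large. The truncated solution is a polynomial in $s$, so we can next choose $\gamma'$ small by continuity, and then $L_*$ large. The tree values of $\operatorname{sig}(h)$ and $\|h\|^2/(nL)$ are then within $\gamma$ of $\xi_a$ and at most $\chi/2$, respectively. Let $\Delta$ be the sum of the deviations of these statistics from their tree values.

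**Uniformity in $\nu$.** For each of the statistics $Z$ involved, put
$$\Psi(\nu)=\mathbb E_\nu[(\tilde Z-\bar Z)^2\mid X,G]\ge0 .$$
This is a polynomial of bounded degree in the scaled cumulants $L^{-2(k-1)}\operatorname{cum}_k(\nu_b)$, for $k\le4J$ and $b\in[q]$. These range over a bounded set.

Consider the laws $\nu_b$ of $L^2\sum_{i\le4J}i\,P_i$, where the $P_i\sim\mathrm{Pois}(w_{b,i}/L^2)$ are independent. Their scaled cumulants are $\sum_ii^kw_{b,i}$, which is an invertible linear function of $w$. Polynomial interpolation on a fixed grid of nonnegative $w$ gives
$$\sup_\nu\Psi(\nu)\le C\sum_{\nu\in\text{grid}}\Psi(\nu).$$
Each grid law is admissible, so each term has expectation at most $C\eta$ by Proposition 10. This proves (2). ∎

### B.3 Seeds

*Proof of Lemma 5.* Let $P$ be the symmetric matrix in which $P_{uw}$ is $L^{-1}$ times the sum of $\prod_eY_e$ over non-backtracking walks from $u$ to $w$ of lengths $1,\dots,\lfloor L\rfloor$. Identify $\psi\in\mathcal H$ with the vector $(\psi(X_u))_u$. Let $\zeta$ be a standard Gaussian vector, so that $L\zeta$ is admissible side information.

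The quantities
$$\frac{\|P\psi\|^2}{nL},\qquad\frac{\|P^2\psi\|^2}{nL^3},\qquad\frac{\|LP\zeta\|^2}{nL}$$
are tree statistics. Their skeletons are paths with three, five and three free vertices. By (14) with $\alpha=1$ and $\beta=\tau=0$, the first has tree value at least $|\psi|^2/3-o_L(1)$.

Apply Proposition 10 to a basis of $\mathcal H$ and its pairwise sums, and average over $\zeta$ in the third statistic. Except with probability $C\eta$ on $\mathcal E$, we get, for all $\psi\in\mathcal H$,
$$\tfrac14nL|\psi|^2\le\|P\psi\|^2\le CnL|\psi|^2,\qquad\|P^2\psi\|^2\le CnL^3|\psi|^2,\qquad L^2\|P\|_F^2\le CnL .$$

Condition on such a graph and labels, and put $f=LP\zeta$. Since $\langle\operatorname{sig}(f),\psi\rangle=L\langle P\psi,\zeta\rangle/n$, the signal is a centered Gaussian vector with covariance between $\eta/4$ and $C\eta$. It lands within $\gamma'/2$ of $\xi_a$ with probability at least $\exp(-C/\eta)$. Because $\eta\to0$, this $C$ does not depend on $\gamma'$.

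Given such a signal, $\zeta=L^{-2}P\psi+\zeta^\perp$, where $|\psi|\le C$ and $\zeta^\perp$ is standard Gaussian on the orthogonal complement of $P\mathcal H$. So
$$\|f\|\le L^{-1}\|P^2\psi\|+L\|P\zeta^\perp\| .$$
By Markov's inequality, $\|f\|^2\le C_1nL$ with conditional probability at least $\frac12$. A list of $\exp(C/\eta)$ independent copies of $f$, for a larger $C$, has the required property. ∎

### B.4 Rounding

*Proof of Lemma 7.* We compare the actual law with an *ideal law*, defined as follows. The search forest consists of $\mathrm{Pois}(N_0)$ independent trees of depth $k$. A vertex with label $a$ has $\mathrm{Pois}(d\pi_b(1+\lambda K(a,b)))$ children with label $b$. The data on $W$ are independent of the forest and follow $\mathbb E'$. Depth-$k$ vertices are joined to $W$ by independent Poisson edges at the usual rates.

**Change of measure.** During the actual search, the undiscovered vertices with label $b$ form a Poisson process of intensity
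$$(n-N_0)\,\pi_b\exp\Big(-\frac dn\sum_{z\text{ processed}}(1+\lambda K(X_z,b))\Big).$$
Until the search aborts, each offspring intensity is therefore the ideal one times a factor $1-O(N_1/n)\le1$.

If a Poisson variable of mean $m$ has its mean multiplied by $1+O(t)$, with $t$ small, the likelihood ratio has fourth moment at most $\exp(Cmt^2)$. So on $\{N\le N_1\}$ the density of the forest has fourth moment at most $\exp(CN_1^3/n^2)\le C$, by (4).

Put $\Sigma=\sum_{z\text{ processed}}K(X_z,\cdot)$. After thinning, the vertices of $W$ with label $b$ have intensity $n'\pi_b\exp(-d\lambda\Sigma(b)/n)$. The arcs inside $W$, and those between $W$ and depth $k$, have not been examined. Let
$$\mathcal O=\{N\le N_1,\ |\Sigma|\le\sqrt n\}.$$
On $\mathcal O$, the full density has bounded fourth moment. Cauchy–Schwarz gives (i).

The actual forest is dominated by the ideal one, whose size has variance $O(N_0d^{2k})$. So $\mathbb P[N>N_1]\le C/N_0$.

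In an ideal tree, the sum of $K(X_z,\cdot)$ over level $i$ has second moment at most
$$C\sum_{l\le i}d^l(d\lambda)^{2(i-l)}\le C(i+1)d^i .$$
Hence $\mathbb E|\Sigma|^2\le CkN_1$ under the ideal law. By Hölder's inequality, the actual probability of $\{N\le N_1,\ |\Sigma|>\sqrt n\}$ is at most $C(kN_1/n)^{3/4}$. Since $k=O(\log L)$, these bounds give $\mathbb P[\mathcal O^c]\le C\eta^{1/4}L^{-1/2}$.

**Fluctuations.** Let $\Phi(h)$ be the ideal conditional mean of $\operatorname{sig}_D(h)$ given the data on $W$. Under this conditioning, $N_0\operatorname{sig}_D(h)$ is a Poisson sum of independent bounded terms. So $\operatorname{sig}_D(h)$ has conditional variance at most $C/N_0$. Changing measure gives the first bound in (ii), because $N_0^{-1/2}\le C\omega\eta^{1/8}$.

**The mean.** Condition on the data on $W$ under the ideal law, and write $m=\operatorname{sig}(h)$. For a depth-$k$ vertex $z$, the variable
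$$y_z=(d\lambda)^{-1}\sum_{w\in W}(A_{zw}-d/n)h_w$$
has mean $m(X_z)$ and variance at most $C\chi L$.

Put $t=\omega(d\lambda)^{-k}$. Let $\phi_l(a)$ be the mean of $\exp(it\sum_zy_z)$, where the sum is over the depth-$k$ descendants of a vertex at depth $k-l$ with label $a$. Write $\phi_l=1+e_l+u_l$, with $e_l$ constant and $\Pi u_l=u_l$. Then
$$\phi_{l+1}=\exp(de_l+d\lambda u_l),\qquad\Phi(h)=\operatorname{Im}u_k,$$
$$|e_0|+|u_0-itm|\le Ct^2(\chi L+|m|^2).$$

The exponent has nonpositive real part, and the exponential is $1$-Lipschitz on that half-plane. Hence $|u_{l+1}|\le\rho^{-1}|u_l|$. Using $\rho^k\le\omega$ and $|u_k|\le1$, we get $|\Phi(h)|\le C\omega(1+|m|)$.

Now suppose $|m|\le3$. We may assume $\Omega\chi\le1\le\chi L$. Then $|u_l|\le C\rho^{k-l}\omega$ and $|e_0|\le C\rho^{2k}\Omega\chi$. Taylor expansion gives
$$|e_{l+1}|\le d|e_l|+C|u_l|^2,\qquad u_{l+1}=d\lambda u_l+O\big((|e_l|+|u_l|)\,|u_l|\big).$$
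Since $d=\rho^{-2}/\theta$ and $\theta^{-k}\le2$, the first inequality yields $|e_l|\le C\rho^{2(k-l)}(\Omega\chi+k\omega^2)$. Summing the second recursion gives
$$|u_k-i\omega m|\le C\omega\,(\Omega\chi+k\omega^2+\omega),$$
where $C$ depends only on $\pi$ and $\lambda$. This is at most $\gamma\omega$ when $\chi$ is small and $L_*$ is large. ∎

## Appendix C Discussions

### C.1 Comparison with the hypergraph model

The sign of the quadratic coefficient is what drives Theorem 2. In the two-community hypergraph model this coefficient is negative for every hyperedge size $r$ [GP24], so our amplification cannot start. Yet for $r\ge7$ and large degree, recovery at the KS threshold is information-theoretically possible [GP24]. The critical point of that model may therefore be computationally hard, unlike the critical point of the graph model with $q\ge5$.

### C.2 Further directions

**Lower bounds.** We do not prove that the exponent $n\epsilon^3$ is optimal. It is the cost of the seed in Lemma 5, and it is natural to ask whether any algorithm does better.

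**Four communities.** For $q=4$, $\lambda<0$ and small degree, reconstruction on the tree is possible below the KS threshold because of a cubic term [MSS23]. Our method needs a positive quadratic term, so efficient recovery at criticality remains open in this case.

**Simpler algorithms.** The exponent in Theorem 1 is large, because of the guesses made in each round. We expect that belief propagation with random restarts also succeeds at the threshold when $q\ge5$.
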